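\documentclass[oneside,a4paper]{amsart}
\usepackage[left=3cm,right=2cm,top=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\qc}{\mathrm{qc}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\st}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ex}{ex}

\begin{document}

\title[]{Existence of very weak solutions to the $p$-Laplace system for all exponents but one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the solvability of the Dirichlet problem for $\Div(|\nabla u|^{p-2}\nabla u)=\Div f$ in the whole range $\max\{1,p-1\}<r<p$ proposed by Iwaniec and Sbordone. Let $p\neq2$ and let the domain be bounded and of class $C^1$. We show that there is exactly one exceptional exponent $r_*$. For $r\neq r_*$, every $f\in L^{r/(p-1)}$ admits a solution in $W^{1,r}_0$ that satisfies the Calder\'on--Zygmund estimate. For $r=r_*$, some $f$ admits no solution in $W^{1,r}$. Moreover, all very weak $p$-harmonic maps in $W^{1,r}_{\loc}$ are weak solutions if and only if $r\ge r_*$. The proof rests on a simultaneous truncation of the gradient and of the solenoidal flux, performed on their potentials, and on a dichotomy for a quasiconvex envelope.
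\end{abstract}

\maketitle

\section{Introduction}
\noindent
This paper deals with the $p$-Laplace system when the right-hand side is too singular for the energy method. Let $n\ge2$, $N\ge1$, $p\in(1,\infty)$, and let $\Omega\subset\R^n$ be a bounded domain. We study
\begin{equation}\label{eq:P}
\begin{cases}
\Div A(\nabla u)=\Div f&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\qquad A(\xi):=|\xi|^{p-2}\xi .
\end{equation}
The field $f:\Omega\to\R^{N\times n}$ is given and $u:\Omega\to\R^N$ is sought. Our results are new also in the scalar case $N=1$.

If $f\in L^{p'}(\Omega)$, one solves \eqref{eq:P} by minimizing $\int_\Omega\frac1p|\nabla u|^p-f\cdot\nabla u$. If $f$ lies only in $L^q(\Omega)$ with $q<p'$, this is no longer possible. Homogeneity suggests looking for a solution with
\begin{equation}\label{eq:CZ}
\int_\Omega|\nabla u|^r\le C\int_\Omega|f|^q,\qquad r=q(p-1).
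\end{equation}
Requiring $r>1$ and $q>1$ leads to the range
\begin{equation}\label{eq:range}
\max\{1,p-1\}<r<p .
\end{equation}

\begin{definition}
Let $r$ satisfy \eqref{eq:range} and let $f\in L^q_{\loc}(\Omega)$. A map $u\in W^{1,r}_{\loc}(\Omega)$ is a \textbf{very weak solution} of $\Div A(\nabla u)=\Div f$ if
\[
\int_\Omega A(\nabla u)\cdot\nabla\varphi=\int_\Omega f\cdot\nabla\varphi\quad\text{for all }\varphi\in C_c^\infty(\Omega;\R^N).
\]
It solves \eqref{eq:P} if in addition $u\in W^{1,r}_0(\Omega)$.
\end{definition}

For $p=2$, linear theory gives solvability and \eqref{eq:CZ} for all $r>1$ on $C^1$ domains. For $p\ne2$ and $r\ge p$, estimates of this type go back to \cite{Iw83,DM}. Iwaniec \cite{Iw92}, Iwaniec and Sbordone \cite{IS} and Lewis \cite{Le} obtained a-priori estimates and regularity of very weak solutions for $r$ slightly below $p$. It was conjectured in \cite{Iw83,IS} that the theory extends to all of \eqref{eq:range}.

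Existence is a separate issue, because a bound in $W^{1,r}$ does not identify the weak limit of $A(\nabla u_k)$. Bul\'i\v{c}ek and Schwarzacher \cite{BS} proved it for $r$ close to $p$. M\^indril\u{a} and Schwarzacher \cite{MS} did so for power-law fluids, again close to the energy exponent. All exponents were reached for systems that are linear at infinity \cite{BuDS}. There is also a separate theory when $\Div f$ is a measure \cite{BG,DHM}.

At the other end of \eqref{eq:range} the conjectures are false. Colombo and Tione \cite{CT} constructed very weak $p$-harmonic functions of infinite energy; see also \cite{KMSX}. Schikorra \cite{Sch} showed that \eqref{eq:CZ} fails as an a-priori estimate for $r$ close to $\max\{1,p-1\}$. These examples do not decide solvability, since a solution other than the energy solution might satisfy \eqref{eq:CZ}. To our knowledge, the following question has remained open for every $r$ outside a neighbourhood of $p$. (See \cite{SS} for recent work on the range of the perturbative theory.)

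\begin{quote}
\emph{For which $r$ in \eqref{eq:range} does \eqref{eq:P} have a solution in $W^{1,r}_0(\Omega)$ for every $f\in L^q(\Omega)$?}
\end{quote}

We prove that for $p\neq2$ this holds for all $r$ with exactly one exception.

\subsection*{Outline of the paper}
Section~2 contains the results and the method, and Section~3 the notation and tools. The exceptional exponent is constructed in Section~4. Section~5 is devoted to the a-priori estimates and Section~6 to existence and non-existence. The truncation is treated in the appendix.

\section{Main results}
\noindent
From now on $p\neq2$, the exponent $r$ satisfies \eqref{eq:range}, and $q=r/(p-1)$.

\subsection{Existence in the full range}

\begin{theorem}\label{thm:main}
There is an exponent $r_*=r_*(n,N,p)$ with $\max\{1,p-1\}<r_*<p$ such that the following holds on every bounded $C^1$ domain $\Omega\subset\R^n$.
\begin{enumerate}[(a)]
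\item If $r\ne r_*$, then for every $f\in L^q(\Omega)$ problem \eqref{eq:P} has a very weak solution $u\in W^{1,r}_0(\Omega)$ that satisfies \eqref{eq:CZ} with $C=C(n,N,p,r,\Omega)$.
\item If $r=r_*$, there is $f\in L^q(\Omega)$ for which $\Div A(\nabla u)=\Div f$ has no very weak solution in $W^{1,r}(\Omega)$, whatever the boundary values.
\end{enumerate}
\end{theorem}

\begin{remark}
Since $q$ may always be lowered, \eqref{eq:P} has a very weak solution whenever $f\in L^q(\Omega)$ for some $q>\max\{1,\frac1{p-1}\}$. The exponent $r_*$ is characterized variationally in Section~4. We do not determine its numerical value.
\end{remark}

The reasons for existence are different on the two sides of $r_*$.

\subsection{A-priori estimates for $r>r_*$}

\begin{theorem}\label{thm:above}
\begin{enumerate}[(a)]
\item Let $\Omega$ be a bounded $C^1$ domain, $r_*<r_0\le r<p$ and $f\in L^q(\Omega)$. Every very weak solution $u\in W^{1,r_0}_0(\Omega)$ of \eqref{eq:P} belongs to $W^{1,r}_0(\Omega)$ and satisfies \eqref{eq:CZ} with $C=C(n,N,p,r,\Omega)$.
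\item If $f$ is bounded, every very weak solution in $W^{1,r_*}_{\loc}$ belongs to $W^{1,p}_{\loc}$.
\end{enumerate}
\end{theorem}

\subsection{Abundance of solutions for $r<r_*$}

\begin{theorem}\label{thm:below}
Let $r<r_*$ and let $\Omega$ be any bounded open set. For all $f\in L^q(\Omega)$, $u_0\in W^{1,r}(\Omega)$ and $\varepsilon>0$ there is a very weak solution $u\in u_0+W^{1,r}_0(\Omega)$ with
\[
\|u-u_0\|_{L^\infty}\le\varepsilon,\qquad
\int_\Omega|\nabla u|^r\le C(n,N,p,r)\int_\Omega\big(|\nabla u_0|^r+|f|^q\big).
\]
Moreover, there is a non-zero, compactly supported $u\in W^{1,r}(\R^n)$ with $\Div A(\nabla u)=0$.
\end{theorem}

The last map cannot lie in $W^{1,p}$. Hence the regularity conjectured in \cite{IS} holds in $W^{1,r}_{\loc}$ precisely when $r\ge r_*$, endpoint included.

\subsection{Truncation of gradient and flux}
The starting point is an idea of \cite{MS}, which builds on \cite{AF,Le,BDS,BS}. A solenoidal field is truncated through its potential, on the level sets of a maximal function, so that the constraint survives. The resulting inequalities are then integrated over the level. In \cite{MS} the truncation serves as a test function, and this ties the method to the energy exponent.

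We truncate both members of the pair $z=(\nabla u,A(\nabla u)-f)$, the second of which is solenoidal. The truncation $z_\lambda$ and the remainder $z-z_\lambda$ are pairs of the same kind. They may therefore be inserted into inequalities at any exponent. The remainder turns qualitative compactness at one exponent into a-priori estimates at all larger ones (Proposition~\ref{pro:periodic}). The truncation shows that such an estimate cannot hold at $r_*$ (Lemma~\ref{lem:down}).

The second ingredient is a dichotomy (Lemma~\ref{lem:rigid}): either approximate solutions are compact, or every field can be corrected to an exact solution. It uses that gradient and flux scale differently when $p\ne2$.

Several other ideas are borrowed. The lower bound for $r_*$ is the laminate computation of \cite{CT}, which uses the staircases of \cite{Fa,AFS}. The iteration in Proposition~\ref{pro:flex} is convex integration in the spirit of \cite{AFS,KMSX}. Level set estimates by comparison go back to \cite{CP}. Links between mean coercivity, regularity and relaxation for cones were studied in \cite{YZ}.

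\section{Notations and preliminary results}
\subsection{Notation}
Let $Q=(-\frac12,\frac12)^n$. Periodic means $Q$-periodic, and a bar denotes the mean over $Q$. Integrals without a domain are taken over $Q$ unless stated otherwise. The Hardy--Littlewood maximal operator is $M$.

\textbf{States.} The following notation covers $p>2$ and $p<2$ at once. Put
\[
m:=\max\{p,p'\}>2,\qquad a(X):=|X|^{m-2}X .
\]
A \emph{state} is a couple $z=(X,Y)$ of $N\times n$ matrices; likewise $z_k=(X_k,Y_k)$, $z'=(X',Y')$. We write $\st{E,B}:=(E,B)$ if $p>2$ and $\st{E,B}:=(B,E)$ if $p<2$. Set
\[
g(z):=a(X)-Y,\quad K:=\{g=0\},\quad [z]:=|X|+|Y|^{\frac1{m-1}},\quad \delta_tz:=(tX,t^{m-1}Y)\ \ (t\ge0).
\]
We call $g(z)$ the \emph{defect}. Note that $\st{E,B}\in K$ if and only if $B=A(E)$. The function $[\,\cdot\,]$ is subadditive, $[\delta_tz]=t[z]$, and $\delta_tK\subset K$.

The exponents $r,q,s$ are always linked by $r/p=q/p'=s/m$. Then \eqref{eq:range} reads $m-1<s<m$, and $[\st{E,B}]^s$ is comparable to $|E|^r+|B|^q$. Put $\LL^s:=L^s\times L^{s/(m-1)}$ and $[z]_s:=\|[z]\|_{L^s}$. The metric $[z-z']_s$ is complete and induces the usual topology of $\LL^s$.

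Finally let
\[
D_s(z):=|g(z)|\,[z]^{s-m+1}.
\]
Then $D_s(\delta_tz)=t^sD_s(z)$, and for every $\varepsilon>0$
\begin{gather}
|g(z)|\le[z]^{m-1},\qquad |g(z)|^{\frac s{m-1}}\le D_s(z)\le[z]^s,\label{eq:D1}\\
|g(z)-g(z')|\le m\,[z-z']\,\big([z-z']+|X|\big)^{m-2},\label{eq:g}\\
|D_s(z)-D_s(z')|\le\varepsilon[z]^s+C_\varepsilon[z-z']^s .\label{eq:D2}
\end{gather}
The last inequality follows from continuity and homogeneity.

\textbf{Pairs.} A \emph{periodic pair} is a periodic field $\st{E,B}$ such that the rows of $E$ are curl-free and those of $B$ are divergence-free. A \emph{test pair} in an open set $U$ is a field
\[
w=\st{\nabla\varphi,\Div\Psi},\qquad(\Div\Psi)_{ij}:=\textstyle\sum_k\partial_k\Psi_{ijk},
\]
with potentials $\varphi,\Psi\in C_c^\infty(U)$ and $\Psi_{ijk}=-\Psi_{ikj}$. If $U$ is not specified, then $U=Q$. Every periodic pair of mean zero has periodic potentials. For $B$ one takes
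\begin{equation}\label{eq:potential}
\Psi_{ijk}=\Delta^{-1}(\partial_kB_{ij}-\partial_jB_{ik}).
\end{equation}

\subsection{Preliminary results}
\textbf{Quasiconvex envelopes.} For a continuous function $G$ of the state let
\[
G^{\qc}(z):=\inf\Big\{\int G(z+w):\ w\text{ a test pair}\Big\}.
\]
The infimum does not change if periodic Lipschitz potentials are admitted. Indeed, these can be rescaled to a small period, cut off near $\partial Q$ and mollified. Let $\mathcal S:=\{|X|\le4,\ |Y|\le4\}$.

\begin{lemma}\label{lem:qc}
Let $s\in(m-1,m)$, and let $G$ be continuous with $-C\le G\le C(1+[\,\cdot\,]^s)$.
\begin{enumerate}[(a)]
\item $G^{\qc}$ is locally Lipschitz, and it is rank-one convex in $X$ and in $Y$ separately. If $0\le G^{\qc}\le\varepsilon$ on $\mathcal S$, its Lipschitz constant on $\{|X|\le1,\ |Y|\le1\}$ is at most $c(n,N)\varepsilon$.
\item $G^{\qc}(\bar z)\le\int G^{\qc}(z)\le\int G(z)$ for every periodic pair $z\in\LL^s$.
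\item If a periodic pair $w\in\LL^s$ has mean zero and vanishes a.e.\ in $Q\setminus O$, where $O\subset Q$, then $|O|\,G^{\qc}(0)\le\int_OG(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $G$ as a function of $(\nabla\varphi,\nabla\Psi)$. By Dacorogna's formula \cite[Chapter~6]{Da}, $G^{\qc}$ is its quasiconvex envelope, and so it is rank-one convex in these variables. If $\nu\perp\tau$ and $|\nu|=1$, the potential $\Psi=(x\cdot\nu)\,\xi\otimes(\tau\otimes\nu-\nu\otimes\tau)$ has a rank-one gradient and $\Div\Psi=\xi\otimes\tau$. This gives the convexity in (a). The Lipschitz bounds hold for every separately convex function.

For smooth $z$, (b) is quasiconvexity. The general case follows by mollification and the growth bound. Finally, (b) gives $G^{\qc}(0)\le(1-|O|)G^{\qc}(0)+\int_OG(w)$, which is (c).
\end{proof}

\textbf{Comparison in the energy space.}

\begin{lemma}\label{lem:comp}
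\begin{enumerate}[(a)]
\item Given $h\in L^{m'}(Q)$ and a matrix $Z$, there is a periodic pair in $\LL^m$ with defect $h$ and $\bar X=Z$. There is also one with defect $h$ and $\bar Y=Z$.
\item Let $z,z'\in\LL^m$ be periodic pairs with $\bar X=\bar X'$ or $\bar Y=\bar Y'$. If $|g(z)-g(z')|\le\kappa(\kappa+|X|)^{m-2}$ for a function $\kappa\ge0$, then
\[
\int|X-X'|^m\le c_1\int\kappa^2(\kappa+|X|)^{m-2},\qquad c_1=c_1(m).
\]
\item Let $s\in(m-1,m)$. Assume that $|g(z_k')|\le|g(z_k)|$, that $X_k-X_k'$ is bounded in $L^m$, and that $\int|g(z_k')|[z_k]^{s-m+1}\to0$. Then $[z_k']\le3[z_k]+2|X_k-X_k'|$ and $\int D_s(z_k')\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider periodic fields $X\in L^m$ satisfying the differential constraint of the first component. Minimize $\int\frac1m|X|^m-h\cdot X$ among those with mean $Z$, respectively $\int\frac1m|X|^m-(h+Z)\cdot X$ among all of them. By the Euler--Lagrange equation, $Y:=a(X)-h$ has the required properties.

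(b) We have $\int(X-X')\cdot(Y-Y')=(\bar X-\bar X')\cdot(\bar Y-\bar Y')=0$. With $d=|X-X'|$, the monotonicity of $a$ gives
\[
c\int d^2(d+|X|)^{m-2}\le\int d\,\kappa(\kappa+|X|)^{m-2}.
\]
The part of the right-hand side where $\kappa\le\varepsilon d$ is absorbed for small $\varepsilon$. On the rest, $d\le\kappa/\varepsilon$.

(c) The pointwise bound follows from $[z']\le2|X'|+|g(z')|^{1/(m-1)}$ and \eqref{eq:D1}. Also $|g(z_k')|^{s/(m-1)}\le|g(z_k')|[z_k]^{s-m+1}$, so $g(z_k')\to0$ in $L^{s/(m-1)}$. By H\"older's inequality, $\int|g(z_k')||X_k-X_k'|^{s-m+1}\to0$, and the claim follows.
\end{proof}

\textbf{Truncation of pairs.} For $\sigma\le\tau$ and $R>0$ we use the functions
\begin{equation}\label{eq:Phi}
\Phi(t):=t^\sigma\min\{t,R\}^{\tau-\sigma}.
\end{equation}
They satisfy $\theta^\tau\Phi(t)\le\Phi(\theta t)\le\theta^\sigma\Phi(t)$ for $0\le\theta\le1$. The next lemma is proved in the appendix.

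\begin{lemma}\label{lem:trunc}
Let $s_0\in(m-1,m)$ and let $z\in\LL^{s_0}$ be a periodic pair of mean zero. There are a function $M_z$ with $[z]\le c_0M_z$ and, for each $\lambda>0$, a periodic pair $z_\lambda$ of mean zero with Lipschitz potentials such that
\[
[z_\lambda]\le c_0\lambda,\qquad z_\lambda=z\ \text{ a.e.\ on }\{M_z\le\lambda\}.
\]
Here $c_0=c_0(n,N,m)\ge1$. Moreover, for $s_0\le\sigma\le\tau\le m$ and all $R$,
\begin{equation}\label{eq:modular}
\int\Phi(M_z)\le C(n,N,m,s_0)\int\Phi([z]).
\end{equation}
\end{lemma}

\textbf{Exponents close to $p$.} We use three known facts.

\begin{theorem}\label{thm:known}
\begin{enumerate}[(a)]
\item If $f$ is bounded, a very weak solution that lies in $W^{1,t}_{\loc}$ for all $t<p$ lies in $W^{1,p}_{\loc}$.
\item If $\Omega$ is a bounded Lipschitz domain and $f=0$, a very weak solution that lies in $W^{1,t}_0(\Omega)$ for all $t<p$ is zero.
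\item If $u\in W^{1,p}(2\mathcal B)$ is $p$-harmonic in a ball $2\mathcal B$, then $(\fint_{\mathcal B}|\nabla u|^p)^{1/p}\le C\fint_{2\mathcal B}|\nabla u|$.
\end{enumerate}
\end{theorem}

Part (a) is contained in \cite{Le}. For (b) see \cite{IS}; the short argument is recalled in the appendix. Part (c) is the usual weak reverse H\"older inequality \cite[Chapter~6]{Gi}.

\section{The critical exponent}

\begin{definition}
For $s\in(m-1,m)$ put $F_s:=D_s^{\qc}$. We call $s$ \textbf{flexible} if $F_s\equiv0$, and \textbf{rigid} otherwise.
\end{definition}

Clearly $F_s\ge0$, $F_s=0$ on $K$, and $F_s(\delta_tz)=t^sF_s(z)$. A \emph{coordinate matrix} has one entry equal to $1$ and all others equal to $0$.

\subsection{Flexible exponents}

\begin{lemma}\label{lem:point}
If $F_s(0,Y_0)=0$ for some $Y_0\ne0$, then $s$ is flexible.
\end{lemma}

\begin{proof}
Let $P,P'$ be signed permutation matrices. The map $w\mapsto Pw(P'\cdot)P'$ preserves test pairs, so $F_s(PXP',PYP')=F_s(X,Y)$. Changing the sign of one row or column of $Y_0$ is a rank-one change. By Lemma~\ref{lem:qc}(a) we may therefore erase rows and columns of $Y_0$ without leaving $\{F_s=0\}$. Using symmetry and homogeneity, we obtain $F_s(0,\pm e)=0$ for every coordinate matrix $e$.

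Fix $(X,Y)$. Since $F_s$ is Lipschitz near $(0,\pm e)$ and $m>2$, we have for $t\to\pm\infty$
\[
F_s(X,Y+te)=|t|^{\frac s{m-1}}F_s\big(|t|^{-\frac1{m-1}}X,\ |t|^{-1}Y\pm e\big)\le C|t|^{\frac{s-1}{m-1}}=o(|t|).
\]
The left-hand side is convex in $t$, hence constant. So $F_s$ does not depend on $Y$, and $F_s(X,Y)=F_s(X,a(X))=0$.
\end{proof}

\begin{proposition}\label{pro:flex}
Let $s$ be flexible.
\begin{enumerate}[(a)]
\item Let $U$ be bounded and open, $\zeta\in\LL^s(U)$ and $\varepsilon>0$. There is an $\LL^s$-limit $w=\st{\nabla v,B}$ of test pairs in $U$, with $v\in W^{1,r}_0(U)$, such that
\[
\zeta+w\in K\ \text{ a.e.},\qquad[w]_s\le C(n,N,p,s)[\zeta]_s,\qquad|v|\le\varepsilon .
\]
\item There is a non-zero periodic pair in $\LL^s$ with mean zero and values in $K$.
\item All exponents close to $s$ are flexible.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1.} We claim that for every state $z$ there is a test pair $w$ with
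\begin{equation}\label{eq:step}
\int D_s(z+w)\le\tfrac14D_s(z),\qquad\int[w]^s\le CD_s(z).
\end{equation}
We may assume $z\notin K$ and $[z]=1$. Let $y=(X,a(X))\in K$. Then $[y]\le2$ and $|z-y|=D_s(z)$.

As $\theta\downarrow0$, the continuous functions $H_\theta:=(D_s+\theta(2+[\,\cdot\,])^s)^{\qc}$ decrease to $F_s=0$. By Dini's theorem the convergence is uniform on $\mathcal S$. The function $G:=(D_s+\theta[\,\cdot-y]^s)^{\qc}$ satisfies $0\le G\le H_\theta$ and $G(y)=0$. By Lemma~\ref{lem:qc}(a) we can fix $\theta$, independently of $z$, so that $G(z)\le\frac18D_s(z)$. Hence some test pair satisfies
\[
\int\big(D_s(z+w)+\theta[z+w-y]^s\big)\le\tfrac14D_s(z).
\]
Since $[z-y]^s\le D_s(z)$ by \eqref{eq:D1}, this proves \eqref{eq:step}.

\emph{Step 2.} For every $\zeta\in\LL^s(U)$ there is a test pair $w$ in $U$, with uniformly small potentials, such that
\begin{equation}\label{eq:step2}
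\int_UD_s(\zeta+w)\le\tfrac12\int_UD_s(\zeta),\qquad\int_U[w]^s\le C\int_UD_s(\zeta).
\end{equation}
If the right-hand sides vanish, take $w=0$. Otherwise approximate $\zeta$ by a field that is constant on finitely many disjoint cubes in $U$ and zero elsewhere. In each cube insert a rescaled copy of the test pair from \eqref{eq:step}. If the approximation is close enough, \eqref{eq:D2} gives \eqref{eq:step2}. Subdividing the cubes makes the potentials as small as we wish.

\emph{Step 3.} Put $\zeta_0=\zeta$ and $\zeta_{j+1}=\zeta_j+w_j$, where $w_j$ comes from Step~2 and has potentials bounded by $2^{-j-1}\varepsilon$. Then $\int_UD_s(\zeta_j)\le2^{-j}[\zeta]_s^s$ and $[w_j]_s\le C2^{-j/s}[\zeta]_s$. So $w=\sum_jw_j$ proves (a).

For (b), apply (a) in $Q$ to $\zeta=\st{\nabla u_0,0}$, where $u_0\in C_c^\infty(Q)$ and $\varepsilon<\sup|u_0|$. The pair $\zeta+w$ has the stated properties.

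\emph{Step 4.} Let $\varepsilon>0$. Each $z\in\mathcal S$ has a test pair with $\int D_s(z+w)<\varepsilon$, and this persists under small changes of $z$ and $s$. By compactness, $F_\sigma\le\varepsilon$ on $\mathcal S$ for $\sigma$ close to $s$. For small $\varepsilon$, the Lipschitz bound used in Step~1 gives $F_\sigma\le\frac12D_\sigma$ on $\{[z]=1\}$, and hence everywhere. Therefore
\[
F_\sigma(z)\le\int F_\sigma(z+w)\le\tfrac12\int D_\sigma(z+w)
\]
for all test pairs. Taking the infimum yields $F_\sigma\le\frac12F_\sigma$, which proves (c).
\end{proof}

\subsection{Rigid exponents}
The next lemma is the heart of the dichotomy. The idea is that a non-trivial approximate solution can be amplified by $\delta_t$. On a large background, a constant added to $Y$ is compensated by a very small change of $X$, because $m>2$. This produces a zero of $F_s$ of the form $(0,Y_0)$.

\begin{lemma}\label{lem:rigid}
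Let $s$ be rigid. Let $z_k\in\LL^s$ be periodic pairs with
\[
\bar X_k=0,\qquad\sup_k\int[z_k]<\infty,\qquad\int D_s(z_k)\to0 .
\]
Then $z_k\to0$ in measure.
\end{lemma}

\begin{proof}
Put $\vartheta(z):=\min\{1,|X|^{2-m}\}$, $G:=D_s+\vartheta$ and $\gamma:=G^{\qc}(0)$.

\emph{Step 1: $\gamma>0$.} Suppose that there are test pairs $w_j=(W_j,V_j)$ with $\int G(w_j)\to0$. Fix a coordinate matrix $e$. Let $z_j'\in\LL^m$ be a periodic pair with defect $g(w_j)$ and $\bar Y_j'=e$. The defects of $w_j+(0,e)$ and $z_j'$ differ by $e$. The function $\kappa=\vartheta(w_j)$ satisfies
\[
1\le\kappa(\kappa+|W_j|)^{m-2}\le2^{m-2}.
\]
So Lemma~\ref{lem:comp}(b) gives $\int|W_j-X_j'|^m\le C\int\vartheta(w_j)\to0$. In particular $\bar X_j'\to0$. By Lemmas~\ref{lem:qc}(b) and~\ref{lem:comp}(c),
\[
F_s(\bar X_j',e)\le\int D_s(z_j')\to0 .
\]
Thus $F_s(0,e)=0$, which contradicts Lemma~\ref{lem:point}.

\emph{Step 2: reduction to mean zero.} Lemma~\ref{lem:point}, continuity and homogeneity give $F_s(0,Y)\ge c|Y|^{s/(m-1)}$. Since $F_s(0,\bar Y_k)\le\int D_s(z_k)$, we get $\bar Y_k\to0$. We have $g(z_k)\to0$ in $L^1$ by \eqref{eq:D1}, and $0<s-m+1<1$. Therefore the hypotheses are preserved when $Y_k$ is replaced by $Y_k-\bar Y_k$. So we may assume $\bar z_k=0$.

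\emph{Step 3.} The distributions of the $z_k$ are tight. Let $\nu$ be the weak limit of a subsequence. It is a probability measure on $K$.

The function $\psi:=\min\{G^{\qc},\vartheta\}$ is continuous, $0\le\psi\le1$, and $G^{\qc}\le D_s+\psi$. Lemma~\ref{lem:qc}(b) gives for every $t>0$
\[
\gamma\le\int G^{\qc}(\delta_tz_k)\le t^s\int D_s(z_k)+\int\psi(\delta_tz_k)\longrightarrow\int_K\psi(\delta_tz)\,d\nu(z).
\]
If $z\in K\setminus\{0\}$, then $X\ne0$, and so $\psi(\delta_tz)\to0$ as $t\to\infty$. Hence $\gamma\le\gamma\,\nu(\{0\})$. By Step~1, $\nu$ is the Dirac mass at $0$. This holds for every limit $\nu$, which proves the lemma.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $s$ be rigid. Let $z_k$ be periodic pairs that are bounded in $\LL^s$, have the same mean $z_0$, and satisfy $\int D_s(z_k)\to0$. Then $z_k\to z_0$ in measure.
\end{lemma}

\begin{proof}
By mollification and \eqref{eq:D2} we may assume that $z_k$ is smooth. Let $z_k'\in\LL^m$ be a periodic pair with defect $g(z_k)$ and $\bar X_k'=0$. Compare it with $z_k-(X_0,0)$. By \eqref{eq:g}, Lemma~\ref{lem:comp}(b) applies with $\kappa=m|X_0|$. So $X_k-X_k'$ is bounded in $L^m$. By Lemma~\ref{lem:comp}(c), $z_k'$ is bounded in $\LL^s$ and $\int D_s(z_k')\to0$. Lemma~\ref{lem:rigid} gives $X_k'\to0$ in measure.

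Next compare $z_k'+(X_0,a(X_0))$ with $z_k$. Their defects differ by
\[
h_k=a(X_k'+X_0)-a(X_k')-a(X_0),
\]
which tends to zero in measure. By \eqref{eq:g}, Lemma~\ref{lem:comp}(b) applies with $\kappa_k=\min\{2m|X_0|,|h_k|^{1/(m-1)}\}$. These functions are bounded and tend to zero in measure, while $|X_k'|^{m-2}$ is equi-integrable. Hence $X_k-X_k'-X_0\to0$ in $L^m$.

It follows that $X_k\to X_0$ and $Y_k\to a(X_0)$ in measure. As $Y_k$ is equi-integrable, $a(X_0)=Y_0$.
\end{proof}

\subsection{Definition of $r_*$}
We now use the truncation for the first time.

\begin{lemma}\label{lem:down}
Let $s\in(m-1,m]$ and assume that
\begin{equation}\label{eq:est}
\int[w]^s\le C\int|g(w)|^{\frac s{m-1}}\quad\text{for all test pairs }w.
\end{equation}
Then $s-\varepsilon$ is rigid for all small $\varepsilon>0$.
\end{lemma}

\begin{proof}
Let $z\in\LL^{s-\varepsilon}$ be a periodic pair with mean zero and values in $K$. Inequality \eqref{eq:est} extends to periodic Lipschitz potentials, so it applies to $z_\lambda$. The defect of $z_\lambda$ vanishes on $\{M_z\le\lambda\}$. Hence
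\[
\int_{\{M_z\le\lambda\}}[z]^s\le C\lambda^s|\{M_z>\lambda\}| .
\]
Multiplying by $\lambda^{-1-\varepsilon}$ and integrating over $(0,\infty)$ gives $\int[z]^sM_z^{-\varepsilon}\le C\varepsilon\int M_z^{s-\varepsilon}$. By H\"older's inequality and \eqref{eq:modular},
\begin{equation}\label{eq:absorb}
\int[z]^{s-\varepsilon}\le\Big(\int[z]^sM_z^{-\varepsilon}\Big)^{1-\frac\varepsilon s}\Big(\int M_z^{s-\varepsilon}\Big)^{\frac\varepsilon s}\le C\varepsilon^{1-\frac\varepsilon s}\int[z]^{s-\varepsilon},
\end{equation}
with $C$ independent of small $\varepsilon$. So $z=0$ if $\varepsilon$ is small, and Proposition~\ref{pro:flex}(b) concludes the proof.
\end{proof}

\begin{proposition}\label{pro:crit}
The flexible exponents form an interval $(m-1,s_*)$ with $m-1<s_*<m$. In particular $s_*$ is rigid. Inequality \eqref{eq:est} fails for $s=s_*$.
\end{proposition}

\begin{proof}
We first show that flexible exponents exist, following the laminate of \cite{CT}. Fix a coordinate matrix $e$. The function $F(x,y):=F_s(xe,ye)$ is separately convex and vanishes where $y=|x|^{m-2}x$. Let $b>0$ and $\beta=b^{m-1}$. Using the zeros $(-b,-\beta)$ and $(2,2^{m-1})$, we find
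\[
F(1,-\beta)\le\frac{1+b}{2+b}F(2,-\beta)\le\frac{1+b}{2+b}\cdot\frac{2^{m-1}+\beta}{2^{m-1}(1+\beta)}F(2,-2^{m-1}\beta).
\]
By homogeneity the right-hand side equals $2^{s-m+1}\omega(b)F(1,-\beta)$, where
\[
\omega(b)=\frac{(1+b)(2^{m-1}+\beta)}{(2+b)(1+\beta)}=1-\frac1b+o\Big(\frac1b\Big)\quad\text{as }b\to\infty,
\]
because $m>2$. Fix $b$ with $\omega(b)<1$. For $s$ close to $m-1$ we get $F(1,-\beta)=0$, and then $F(0,-\beta)=0$ by convexity. So $s$ is flexible by Lemma~\ref{lem:point}.

Let $s$ be flexible and $m-1<\sigma<s$. The pair from Proposition~\ref{pro:flex}(b), taken as a constant sequence, violates the conclusion of Lemma~\ref{lem:rigid} at $\sigma$. So $\sigma$ is flexible. Together with Proposition~\ref{pro:flex}(c), this shows that the flexible exponents form an open interval $(m-1,s_*)$.

Inequality \eqref{eq:est} holds for $s=m$, since $\int|X|^m=\int g(w)\cdot X$ for a test pair $w=(X,Y)$. Lemma~\ref{lem:down} therefore gives $s_*<m$. The same lemma excludes \eqref{eq:est} at $s_*$.
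\end{proof}

We define $r_*:=s_*p/m$.

\section{A-priori estimates}
\subsection{The periodic case}
We first make Lemma~\ref{lem:rigid} quantitative. Define the excess of a state by
\[
\ex(z):=\big(|g(z)|-(1+|X|)^{m-2}\big)_+ .
\]

\begin{lemma}\label{lem:level}
For every $T\ge1$ there is $\Lambda_T$ such that all test pairs $w=(X,Y)$ satisfy
\[
|\{|X|>T\}|\le2^{m+1}c_1T^{-m}\int(1+[w])^{m-1}+\Lambda_T\int\ex(w)[w]^{s_*-m+1}.
\]
\end{lemma}

\begin{proof}
Suppose that $w_k=(X_k,Y_k)$ violates this with $\Lambda_T=k$. The left-hand side is at most $1$. Hence $I_k:=\int(1+[w_k])^{m-1}$ is bounded, and $\int\ex(w_k)[w_k]^{s_*-m+1}\to0$.

Write $g(w_k)=g_k'+h_k$ with $|g_k'|=\ex(w_k)$ and $|h_k|\le(1+|X_k|)^{m-2}$. Let $z_k'\in\LL^m$ be a periodic pair with defect $g_k'$ and $\bar X_k'=0$. Lemma~\ref{lem:comp}(b) with $\kappa=1$ gives $\int|X_k-X_k'|^m\le c_1I_k$. By Lemmas~\ref{lem:comp}(c) and~\ref{lem:rigid}, $X_k'\to0$ in measure. Thus
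\[
2^{m+1}c_1T^{-m}I_k<|\{|X_k|>T\}|\le2^mc_1T^{-m}I_k+o(1).
\]
This is impossible, since $I_k\ge1$.
\end{proof}

\begin{proposition}\label{pro:periodic}
Let $s_*<\sigma\le\tau<m$ and let $\Phi$ be as in \eqref{eq:Phi}. Let $z\in\LL^{s_*}$ be a periodic pair of mean zero. If $z+\zeta\in K$ a.e.\ for some $\zeta\in\LL^\sigma(Q)$, then
\[
\int\Phi([z])\le C\int\Phi([\zeta]),\qquad C=C(n,N,p,\sigma,\tau).
\]
\end{proposition}

\begin{proof}
Put $H:=M_z+[\zeta]$. From $z+\zeta\in K$ and \eqref{eq:g} we get
\begin{equation}\label{eq:H}
[z]\le2|X|+[\zeta],\qquad|g(z)|\le C[\zeta]H^{m-2}.
\end{equation}

\emph{Step 1: a level set inequality.} Let $\chi$ be continuous with $0\le\chi\le1$, $\chi=0$ on $[0,T]$ and $\chi=1$ on $[2T,\infty)$. For a state $y=(y_1,y_2)$ put
\[
G(y):=2^{m+1}c_1T^{-m}(1+[y])^{m-1}+\Lambda_T\ex(y)[y]^{s_*-m+1}-\chi(|y_1|).
\]
Lemma~\ref{lem:level} gives $G^{\qc}(0)\ge0$.

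Let $\lambda>0$, $\mu:=mc_0\lambda$, and consider the rescaled remainder $w:=\delta_{1/\mu}(z-z_\lambda)$. It is a periodic pair of mean zero that vanishes outside $O:=\{M_z>\lambda\}$. By Lemma~\ref{lem:qc}(c),
\[
\int_OG(w)\ge0 .
\]
On $O$ we have $1+[w]\le CH/\lambda$. Inequality \eqref{eq:g}, applied to $z-z_\lambda$ and $z$, gives $\ex(w)\le\mu^{1-m}|g(z)|$. Where $|X|>3T\mu$, the first component of $w$ has modulus at least $2T$. Together with \eqref{eq:H} this yields
\begin{equation}\label{eq:good}
|\{|X|>3mc_0T\lambda\}|\le\frac{C}{T^m\lambda^{m-1}}\int_{\{H>\lambda\}}H^{m-1}+\frac{C_T}{\lambda^{s_*}}\int_{\{H>\lambda\}}[\zeta]H^{s_*-1},
\end{equation}
where $C$ does not depend on $T$.

\emph{Step 2: integration over the level.} In this step we allow any exponents $s_*\le\sigma\le\tau<m$ in $\Phi$, and we assume $H\in L^\sigma$. Multiply \eqref{eq:good} by $\Phi(\lambda)/\lambda$ and integrate over $(0,\infty)$. The left-hand side is then at least $cT^{-\tau}\int\Phi(|X|)$. Since $\sigma>m-1$, the first term on the right is at most $CT^{-m}\int\Phi(H)$. By \eqref{eq:modular} and \eqref{eq:H},
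\[
\int\Phi(H)\le C\int\Phi(|X|)+C\int\Phi([\zeta]).
\]
As $\tau<m$ and $\int\Phi(H)<\infty$, we can fix $T$ so large that this first term is absorbed. We obtain
\begin{equation}\label{eq:integrated}
\int\Phi(H)\le C\int\Phi([\zeta])+C\int[\zeta]H^{s_*-1}\int_0^H\frac{\Phi(\lambda)}{\lambda^{s_*+1}}\,d\lambda\,dx .
\end{equation}
If $\sigma>s_*$, the last integrand in $x$ is at most $C[\zeta]\Phi(H)/H$. Since $[\zeta]\le H$,
\[
[\zeta]\Phi(H)/H\le\varepsilon\Phi(H)+\varepsilon^{-m}\Phi([\zeta])\qquad(0<\varepsilon<1).
\]
A second absorption proves the proposition under the extra assumption $H\in L^\sigma$.

\emph{Step 3: removal of the extra assumption.} We know that $H\in L^{s_*}$. Use \eqref{eq:integrated} with the exponents $(s_*,\sigma_1)$, where $s_*<\sigma_1<\sigma$. Uniformly in $R$, its right-hand side is at most
\[
C\int\big([\zeta]^{\sigma_1}+[\zeta]H^{\sigma_1-1}\big).
\]
Since $[\zeta]\in L^\sigma$ and $\sigma>s_*$, H\"older's inequality shows that this is finite for $\sigma_1$ close to $s_*$. Letting $R\to\infty$ gives $H\in L^{\sigma_1}$. Step~2 with the exponents $(\sigma_1,\sigma)$ and $R\to\infty$ then gives $H\in L^\sigma$.
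\end{proof}

\subsection{Localization and compactness}
All periodic results hold on any cube, with the same constants. Let $z=\st{\nabla u,B}$ on a cube $Q'$, where $u\in W^{1,r}$, $B\in L^q$ and $\Div B=0$. Let $\eta\in C_c^\infty(Q')$ with $0\le\eta\le1$. Then $\delta_\eta z=\st{\eta_1\nabla u,\eta_2B}$, where $\eta_1,\eta_2\in C^1_c(Q')$ are $\eta$ and $\eta^{m-1}$ in some order. Define
\begin{equation}\label{eq:loc}
\hat z:=\delta_\eta z+\ell,\qquad\ell:=\Big\langle u\otimes\nabla\eta_1,\ -\nabla\Delta^{-1}(B\nabla\eta_2)-\fint_{Q'}\eta_2B\Big\rangle,
\end{equation}
with the periodic Laplacian. Then $\hat z$ is a $Q'$-periodic pair of mean zero. The map $(u,B)\mapsto\ell$ is linear and acts on each component separately. By the theorems of Sobolev and Rellich, it is bounded from $W^{1,r}\times L^q$ into $\LL^{n's}$, where $n'=n/(n-1)$, and compact into $\LL^s$.

To a very weak solution we associate
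\begin{equation}\label{eq:assoc}
z=\st{\nabla u,A(\nabla u)-f},\qquad\zeta=\st{0,f},\qquad\text{so that }z+\zeta\in K .
\end{equation}

\begin{lemma}\label{lem:compact}
Let $r>r_*$. Let $u_k$ be very weak solutions with data $f_k\to f$ in $L^q(\Omega)$, and let $u_k\rightharpoonup u$ in $W^{1,r}(\Omega)$. Then, along a subsequence, $\nabla u_k\to\nabla u$ in measure, and $u$ is a very weak solution with datum $f$.
\end{lemma}

\begin{proof}
Define $z_k,\zeta_k$ by \eqref{eq:assoc} and put $\zeta=\st{0,f}$. Along a subsequence, $z_k\rightharpoonup z=\st{\nabla u,B}$ with $\Div B=0$. We may also assume that
\[
\min\{1,[z_k-z]\}\rightharpoonup\omega,\qquad[z_k-z]^{s_*}\rightharpoonup V\qquad\text{in }L^{s/s_*}(\Omega).
\]
It suffices to prove $\omega=0$. Indeed, then $z_k\to z$ in measure and $z+\zeta\in K$.

Let $x_0$ be a Lebesgue point of $\omega$ and $V$, let $Q_\rho=x_0+\rho Q$ and $y_0=(z+\zeta)(x_0)$. For almost every such point, $\fint_{Q_\rho}[z+\zeta-y_0]^{s_*}\to0$ as $\rho\to0$. Let $\theta\in(0,1)$. Apply \eqref{eq:loc} on $Q_\rho$ to $z_k-z$, with $\eta=1$ on $Q_{(1-\theta)\rho}$. This gives periodic pairs
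\[
y_k=y_0+\delta_\eta(z_k-z)+\ell_k
\]
of mean $y_0$, and $\ell_k\to0$ in $\LL^s$ by compactness. Letting first $k\to\infty$ and then $\rho\to0$, we find
\begin{gather*}
\limsup\fint_{Q_\rho}[y_k-z_k-\zeta_k]^{s_*}\le C\theta V(x_0),\qquad
\limsup\fint_{Q_\rho}[y_k-y_0]^{s_*}\le CV(x_0),\\
\liminf\fint_{Q_\rho}\min\{1,[y_k-y_0]\}\ge(1-\theta)^n\omega(x_0).
\end{gather*}
Choose a diagonal sequence with $\theta\to0$ and rescale it to $Q$. Since $z_k+\zeta_k\in K$, inequality \eqref{eq:D2} shows that it satisfies the hypotheses of Lemma~\ref{lem:stable} at $s_*$. Hence $\omega(x_0)=0$.
\end{proof}

\begin{lemma}\label{lem:gain}
Let $s_*\le\sigma<\tau<m$ with $\tau\le n'\sigma$. Let $u$ be a very weak solution with $z\in\LL^\sigma(\Omega)$ and $\zeta\in\LL^\tau(\Omega)$. Then $z\in\LL^\tau_{\loc}(\Omega)$. If in addition $\sigma>s_*$, $\Omega$ is a bounded $C^1$ domain and $u$ has zero trace, then on $\Omega$
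\begin{equation}\label{eq:gain}
[z]_\tau\le C[\zeta]_\tau+C[z]_\sigma .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Interior.} Apply \eqref{eq:loc} on a cube compactly contained in $\Omega$ and put $\hat\zeta:=\delta_\eta\zeta-\ell\in\LL^\tau$. Then $\hat z+\hat\zeta=\delta_\eta(z+\zeta)\in K$. Proposition~\ref{pro:periodic} with $\Phi(t)=t^\tau$ gives
\begin{equation}\label{eq:patch}
[\delta_\eta z]_\tau\le C[\zeta]_\tau+C[\ell]_\tau .
\end{equation}

\emph{Boundary.} Let $\varepsilon>0$. After a rigid motion, $\Omega$ is given near a boundary point by $x_n>h(x')$ with $|\nabla h|\le\varepsilon$. Put $\Theta(y)=(y',y_n+h(y'))$ and $J=\nabla\Theta$, so that $\det J=1$. On the upper half of a small cube centred at $0$ define
\[
\tilde u=u\circ\Theta,\quad\tilde B=\big((A(\nabla u)-f)\circ\Theta\big)J^{-T},\quad\tilde z=\st{\nabla\tilde u,\tilde B},\quad\tilde\zeta=(z+\zeta)\circ\Theta-\tilde z .
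\]
Then $\Div\tilde B=0$ and $\tilde z+\tilde\zeta\in K$. With $\varepsilon'=C\varepsilon^{1/(m-1)}$ we have
\[
[\tilde\zeta]\le[\zeta]\circ\Theta+\varepsilon'[\tilde z].
\]

Let $S$ be the reflection in $\{y_n=0\}$. Extend $\tilde u$ oddly and $[\zeta]\circ\Theta$ evenly. Extend each matrix field $Z$ by $Z(Sy)=-Z(y)S$. The inclusion in $K$ and the bound on $\tilde\zeta$ persist. The extension of $\tilde u$ is a Sobolev map, because its trace vanishes. The extension of $\tilde B$ is solenoidal: testing it with $\varphi$ amounts to testing on the upper half with $\varphi-\varphi\circ S$, which vanishes on $\{y_n=0\}$.

Now apply \eqref{eq:loc} to $\tilde z$. For $\varepsilon'\le1$ the field $\hat\zeta=\delta_\eta\tilde\zeta-\ell$ satisfies
\[
\hat z+\hat\zeta\in K,\qquad[\hat\zeta]\le[\zeta]\circ\Theta+2[\ell]+\varepsilon'[\hat z].
\]
Use Proposition~\ref{pro:periodic} with the exponents $(\sigma,\tau)$. Its constant depends neither on $R$ nor on the cube, and $\int\Phi([\hat z])$ is finite. So the last term is absorbed for small $\varepsilon$. Letting $R\to\infty$ gives \eqref{eq:patch} for $\tilde z$.

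In all patches $[\ell]_\tau\le C[z]_\sigma$, by Poincar\'e's inequality on $\Omega$. A finite covering of $\overline\Omega$ proves \eqref{eq:gain}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:above}}
If $f$ is bounded, repeated use of the interior part of Lemma~\ref{lem:gain} gives $u\in W^{1,t}_{\loc}$ for all $t<p$. So (b) follows from Theorem~\ref{thm:known}(a).

In (a), repeated use of \eqref{eq:gain} gives $u\in W^{1,r}_0(\Omega)$. If $f=0$, it gives $u\in W^{1,t}_0(\Omega)$ for all $t<p$, and then $u=0$ by Theorem~\ref{thm:known}(b).

It remains to prove $[z]_s\le C[\zeta]_s$. If this fails, the scaling $\delta_t$ provides solutions $u_k\in W^{1,r}_0(\Omega)$ with $[z_k]_s=1$ and $f_k\to0$ in $L^q$. By Lemma~\ref{lem:compact}, along a subsequence $\nabla u_k$ converges in measure to the gradient of a solution in $W^{1,r}_0(\Omega)$ with $f=0$. We have just seen that this solution is zero. Hence $[z_k]_\sigma\to0$ for all $\sigma<s$. Choose $\sigma\in(s_*,s)$ with $s\le n'\sigma$. Then \eqref{eq:gain} gives $[z_k]_s\to0$, a contradiction. \qed

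\section{Existence of very weak solutions}
\noindent
We now prove Theorems~\ref{thm:main} and~\ref{thm:below}.

\subsection{The case $r>r_*$}
Let $f_k:=f\chi_{\{|f|\le k\}}$ and let $u_k\in W^{1,p}_0(\Omega)$ be the corresponding energy solutions. By Theorem~\ref{thm:above}(a),
\[
\int_\Omega|\nabla u_k|^r\le C\int_\Omega|f|^q .
\]
A subsequence converges weakly in $W^{1,r}_0(\Omega)$. By Lemma~\ref{lem:compact} the limit solves \eqref{eq:P}, and it satisfies \eqref{eq:CZ} by lower semicontinuity.

\subsection{The case $r<r_*$}
Here $s$ is flexible. Apply Proposition~\ref{pro:flex}(a) with $U=\Omega$ and $\zeta=\st{\nabla u_0,f}$. Then $u:=u_0+v$ satisfies $A(\nabla u)=f+B$ with $\Div B=0$, and it obeys the bounds of Theorem~\ref{thm:below}. The choice $u_0=0$ completes the proof of Theorem~\ref{thm:main}(a).

Now let $f=0$, $u_0\in C_c^\infty(\Omega)$ and $\varepsilon<\sup|u_0|$. Then $u\ne0$, and $\st{\nabla u,A(\nabla u)}$ is a limit of test pairs. So the extension of $u$ by zero solves $\Div A(\nabla u)=0$ in $\R^n$. This proves Theorem~\ref{thm:below}.

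\subsection{Non-existence for $r=r_*$}
Let $r=r_*$ and $s=s_*$. Choose balls $\mathcal B_j$ such that the balls $4\mathcal B_j\subset\Omega$ are disjoint. By Proposition~\ref{pro:crit}, inequality \eqref{eq:est} fails. After rescaling we find test pairs $w_j=\st{\nabla\varphi_j,B_j}$ in $\mathcal B_j$ with
\[
\int_{\mathcal B_j}[w_j]^s=1,\qquad\int_{\mathcal B_j}|g(w_j)|^{\frac s{m-1}}\le2^{-j}.
\]
Put $f_j:=A(\nabla\varphi_j)-B_j$. If $p>2$, then $f_j=g(w_j)$. If $p<2$, then $A=a^{-1}$ is H\"older continuous and $|f_j|\le C|g(w_j)|^{p-1}$. In both cases $\int_\Omega|f_j|^q\le C2^{-j}$. Hence $f:=\sum_jf_j\in L^q(\Omega)$.

Suppose that $u\in W^{1,r}(\Omega)$ is a very weak solution with this datum. In $4\mathcal B_j$ the datum is bounded, so $u\in W^{1,p}_{\loc}(4\mathcal B_j)$ by Theorem~\ref{thm:above}(b). Moreover $u$ is $p$-harmonic in $4\mathcal B_j\setminus\overline{\mathcal B_j}$. On $\mathcal A_j:=3\mathcal B_j\setminus2\mathcal B_j$, Theorem~\ref{thm:known}(c) and a covering give
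\begin{equation}\label{eq:annulus}
\fint_{\mathcal A_j}|\nabla u|^p\le C\Big(\fint_{4\mathcal B_j}|\nabla u|^r\Big)^{p/r}.
\end{equation}
Here and below $C$ does not depend on $j$.

In $4\mathcal B_j$ we have $\Div(A(\nabla u)-A(\nabla\varphi_j))=0$. Test this with $\eta\,(u-\fint_{\mathcal A_j}u)-\varphi_j$, where $\eta\in C_c^\infty(3\mathcal B_j)$ is a standard cut-off equal to $1$ on $2\mathcal B_j$. Since $\varphi_j=0$ on $\mathcal A_j$, Poincar\'e's inequality gives
\[
\int_{2\mathcal B_j}\big(A(\nabla u)-A(\nabla\varphi_j)\big)\cdot(\nabla u-\nabla\varphi_j)\le C\int_{\mathcal A_j}|\nabla u|^p .
\]
The integrand on the left is non-negative. Where $|\nabla\varphi_j|\ge2|\nabla u|$, it is at least $c|\nabla\varphi_j|^p$. Using H\"older's inequality and \eqref{eq:annulus} on that set, and the pointwise bound on its complement, we obtain
\[
\int_{\mathcal B_j}|\nabla\varphi_j|^r\le C\int_{4\mathcal B_j}|\nabla u|^r .
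\]
Consequently
\[
1=\int_{\mathcal B_j}[w_j]^s\le C\int_{\mathcal B_j}\big(|\nabla\varphi_j|^r+|f_j|^q\big)\le C\int_{4\mathcal B_j}|\nabla u|^r+C2^{-j}.
\]
The right-hand side tends to zero, because the balls $4\mathcal B_j$ are disjoint. This contradiction proves Theorem~\ref{thm:main}(b). \qed

\appendix
\section{Construction of the truncation}
\subsection{Proof of Lemma~\ref{lem:trunc}}
As in \cite{BDS,MS}, we modify the potentials and differentiate afterwards. Only first derivatives of the potentials occur, so the classical truncation of \cite{AF} suffices.

Let $\alpha$ and $\beta$ be the periodic potentials of $X$ and $Y$, with \eqref{eq:potential} used for the solenoidal component. Set
\[
M_z:=M(\nabla\alpha)+M(\nabla\beta)^{\frac1{m-1}} .
\]
Clearly $[z]\le c_0M_z$ a.e. At Lebesgue points,
\[
|\alpha(x)-\alpha(y)|\le C|x-y|\big(M(\nabla\alpha)(x)+M(\nabla\alpha)(y)\big),
\]
and the same holds for $\beta$. Up to a null set, $\alpha$ and $\beta$ are therefore Lipschitz on the periodic set $\{M_z\le\lambda\}$, with constants $C\lambda$ and $C\lambda^{m-1}$. Extend their independent components by McShane's formula, which preserves periodicity. If the set is null, take zero instead. Let $z_\lambda$ be the pair generated by the extensions. It has mean zero and satisfies $[z_\lambda]\le c_0\lambda$. It equals $z$ a.e.\ on $\{M_z\le\lambda\}$, because two Sobolev functions have the same gradient a.e.\ where they agree.

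The maps $X\mapsto M(\nabla\alpha)$ and $Y\mapsto M(\nabla\beta)$ are restrictions of sublinear operators $\mathcal T$ that are bounded on all $L^t(Q)$, $1<t<\infty$. Indeed, each is either $M$ or the composition of $M$ with a singular integral. For $1<t_0<t_1<\infty$ it follows that
\[
|\{\mathcal Th>\lambda\}|\le C\lambda^{-t_0}\int_{\{|h|>\lambda\}}|h|^{t_0}+C\lambda^{-t_1}\int_{\{|h|\le\lambda\}}|h|^{t_1}.
\]
Choose $t_0<s_0/(m-1)$ and $t_1=m+1$. Integrate against $\Phi(\lambda)\,d\lambda/\lambda$ for $h=X$, and against $\Phi(\lambda^{1/(m-1)})\,d\lambda/\lambda$ for $h=Y$. The growth exponents of both functions lie in $[s_0/(m-1),m]\subset(t_0,t_1)$. So Fubini's theorem gives \eqref{eq:modular}. \qed

\subsection{Zero boundary values}
We recall the proof of Theorem~\ref{thm:known}(b), by the method of \cite{Le}. Extend $u$ by zero and put $H=M(\nabla u)$. On a Lipschitz domain, $|u|\le CH\operatorname{dist}(\cdot,\R^n\setminus\Omega)$. Hence $u$ is $C\lambda$-Lipschitz on $\{H\le\lambda\}\cup(\R^n\setminus\Omega)$. Testing the equation with a Lipschitz extension from this set gives
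\[
\int_{\{H\le\lambda\}}|\nabla u|^p\le C\lambda\int_{\{H>\lambda\}}|\nabla u|^{p-1}.
\]
Integration against $\lambda^{-1-\varepsilon}d\lambda$ yields $\int_\Omega|\nabla u|^pH^{-\varepsilon}\le C\varepsilon\int_\Omega H^{p-\varepsilon}$. For small $\varepsilon$, the argument in \eqref{eq:absorb} gives $\nabla u=0$. \qed

{\small
\begin{thebibliography}{99}
\bibitem{AF} E.~Acerbi, N.~Fusco, An approximation lemma for $W^{1,p}$ functions, in: \emph{Material Instabilities in Continuum Mechanics}, Oxford Univ. Press, 1988, 1--5.
\bibitem{AFS} K.~Astala, D.~Faraco, L.~Sz\'ekelyhidi, Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008), 1--50.
\bibitem{BG} L.~Boccardo, T.~Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, \emph{J. Funct. Anal.} 87 (1989), 149--169.
\bibitem{BDS} D.~Breit, L.~Diening, S.~Schwarzacher, Solenoidal Lipschitz truncation for parabolic PDEs, \emph{Math. Models Methods Appl. Sci.} 23 (2013), 2671--2700.
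\bibitem{BuDS} M.~Bul\'i\v{c}ek, L.~Diening, S.~Schwarzacher, Existence, uniqueness and optimal regularity results for very weak solutions to nonlinear elliptic systems, \emph{Anal. PDE} 9 (2016), 1115--1151.
\bibitem{BS} M.~Bul\'i\v{c}ek, S.~Schwarzacher, Existence of very weak solutions to elliptic systems of $p$-Laplacian type, \emph{Calc. Var. Partial Differential Equations} 55 (2016), Art.~52.
\bibitem{CP} L.~Caffarelli, I.~Peral, On $W^{1,p}$ estimates for elliptic equations in divergence form, \emph{Comm. Pure Appl. Math.} 51 (1998), 1--21.
\bibitem{CT} M.~Colombo, R.~Tione, Non-classical solutions of the $p$-Laplace equation, \emph{J. Eur. Math. Soc.}; arXiv:2201.07484.
\bibitem{Da} B.~Dacorogna, \emph{Direct Methods in the Calculus of Variations}, 2nd ed., Springer, 2008.
\bibitem{DM} E.~DiBenedetto, J.~Manfredi, On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems, \emph{Amer. J. Math.} 115 (1993), 1107--1134.
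\bibitem{DHM} G.~Dolzmann, N.~Hungerb\"uhler, S.~M\"uller, Non-linear elliptic systems with measure-valued right hand side, \emph{Math. Z.} 226 (1997), 545--574.
\bibitem{Fa} D.~Faraco, Milton's conjecture on the regularity of solutions to isotropic equations, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 20 (2003), 889--909.
\bibitem{Gi} E.~Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.
\bibitem{Iw83} T.~Iwaniec, Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators, \emph{Studia Math.} 75 (1983), 293--312.
\bibitem{Iw92} T.~Iwaniec, $p$-harmonic tensors and quasiregular mappings, \emph{Ann. of Math.} (2) 136 (1992), 589--624.
\bibitem{IS} T.~Iwaniec, C.~Sbordone, Weak minima of variational integrals, \emph{J. Reine Angew. Math.} 454 (1994), 143--161.
\bibitem{KMSX} B.~Kleiner, S.~M\"uller, L.~Sz\'ekelyhidi, X.~Xie, Rigidity of Euclidean product structure: breakdown for low Sobolev exponents, \emph{Commun. Pure Appl. Anal.} 23 (2024).
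\bibitem{Le} J.~L.~Lewis, On very weak solutions of certain elliptic systems, \emph{Comm. Partial Differential Equations} 18 (1993), 1515--1537.
\bibitem{MS} C.~M\^indril\u{a}, S.~Schwarzacher, Existence of steady very weak solutions to Navier--Stokes equations with non-Newtonian stress tensors, arXiv:1911.02055.
\bibitem{SS} S.~Schiffer, A.~Sharif, Very weak solutions of nonlinear elliptic systems with Orlicz growth, arXiv:2611.27385.
\bibitem{Sch} A.~Schikorra, Failure of $L^r$-Calder\'on--Zygmund estimates for the $p$-Laplace equation for small $r$, preprint, 2024.
\bibitem{YZ} B.~Yan, Z.~Zhou, $L^p$-mean coercivity, regularity and relaxation in the calculus of variations, \emph{Nonlinear Anal.} 46 (2001), 835--851.
\end{thebibliography}
}

\end{document}
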